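\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Dec}{Dec}

\title{Every hereditary affine-invariant property\\ over the integers is testable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $R\ge 2$, and call a coloring of $\{1,\dots,N\}$ with $R$ colors a word. A property of words is hereditary if it is preserved by restriction to arithmetic progressions. We prove that every hereditary property is testable with one-sided error and a number of queries independent of $N$. If the property is locally characterized, the test is proximity-oblivious. We deduce an induced arithmetic removal lemma in the integers, for an arbitrary finite or infinite family of translation-invariant linear systems. Results of this kind were previously available for vector spaces over a fixed finite field.

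We also show that the removal lemma becomes false if translation invariance is dropped, or if the interval is replaced by a cyclic group of prime order.

The proof adapts the method of Bhattacharyya, Fischer, Hatami, Hatami and Lovett, which combines the equidistribution of regular factors with a selection of subatoms. A nilmanifold has no atoms that respect linear patterns. In their place we select a random progression inside a much longer word.
\end{abstract}

\section{Introduction}

A property is testable if a bounded number of random queries can distinguish objects that have it from objects that are far from having it. For dense graphs, Alon and Shapira \cite{AS08} showed that all hereditary properties are testable. For functions on $\F_p^n$, Bhattacharyya, Fischer, Hatami, Hatami and Lovett \cite{BFHHL} proved the corresponding statement for affine-invariant properties of bounded complexity, and Tidor and Zhao \cite{TZ22} later removed the bound. The combinatorial content of each theorem is an \emph{induced removal lemma}: a coloring with few forbidden patterns can be changed in a few places so that none remain.

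This paper proves the induced removal lemma for the integers. The difficulty lies in the word ``induced''. It is known that linear patterns can be destroyed by \emph{deleting} a few integers \cite{Gre05,KSV12,Sha10}. Here every integer must keep some color, and a new color may create new patterns.

\subsection{Testability and Invariances}

Write $[N]=\{1,\dots,N\}$. A \emph{word} of length $N$ is a map $w:[N]\to[R]$, and a \emph{property} $\cP$ is a set of words. For two words of the same length, $\dist(v,w)$ is the fraction of positions at which they differ. We call $w$ \emph{$\eps$-far} from $\cP$ if $\dist(v,w)>\eps$ for every $v\in\cP$ of the same length.

\begin{definition}[Testability]
A property $\cP$ is \emph{testable} if for every $\eps>0$ there are $k$, $\delta>0$ and a randomized algorithm with the following behavior. Given $N$, it reads at most $k$ letters of a word $w$ of length $N$. It never rejects when $w\in\cP$, and it rejects with probability at least $\delta$ when $w$ is $\eps$-far from $\cP$. The test is \emph{proximity-oblivious} if one algorithm, with one value of $k$, serves for all $\eps$.
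\end{definition}

The symmetries we consider are the affine maps $n\mapsto x+nz$, with $x\in\Z$ and $z\ge1$. If such a map sends $[k]$ into $[N]$, we call the word
\[
(w(x+z),\,w(x+2z),\,\dots,\,w(x+kz))
\]
a \emph{progression of $w$}.

\subsection{Locally Characterized Properties}

We say that $\cP$ is \emph{$k$-locally characterized} if a word belongs to $\cP$ exactly when all of its progressions of length at most $k$ do. For example, one may forbid any list of color patterns on $k$-term progressions.

\begin{theorem}\label{thm:local}
Every $k$-locally characterized property of words has a proximity-oblivious test with $k$ queries.
\end{theorem}

\subsection{Hereditary Properties}

A property is \emph{hereditary} if it contains all progressions of its members. Locally characterized properties are hereditary, but a general hereditary property needs forbidden progressions of unbounded length.

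\begin{theorem}\label{thm:her}
Every hereditary property of words is testable.
\end{theorem}

Here is a family of examples, modeled on the degree-structural properties of \cite{BFHHL}. Fix degrees $d_1,\dots,d_c$ and an arbitrary function $\Theta:(\R/\Z)^c\to[R]$. Consider the words
\[
n\mapsto\Theta(P_1(n),\dots,P_c(n)),
\]
where each $P_l$ is a real polynomial of degree at most $d_l$. These words form a hereditary property, as does any union of such classes. All of these properties are therefore testable.

\subsection{Formal Version of the Main Result}

For words $v$ and $w$ of lengths $k$ and $N$, the \emph{density} of $v$ in $w$ is
\[
\rho(v,w)=\frac1{N^2}\,\#\{(x,z)\in\Z\times[N]:\ x+nz\in[N]\text{ and }w(x+nz)=v(n)\text{ for all }n\in[k]\}.
\]

\begin{theorem}[Main theorem]\label{thm:main}
For every property $\cP$ and every $\eps>0$ there are $k$ and $\delta>0$ with the following property. If $w$ is $\eps$-far from $\cP$, then $\rho(v,w)\ge\delta$ for some word $v\notin\cP$ of length at most $k$.
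\end{theorem}

\subsubsection{Induced constraints}

An \emph{induced constraint} is a pair $(A,\sigma)$, where $A$ is an $r\times m$ integer matrix of rank $r\ge1$ and $\sigma\in[R]^m$. It is \emph{translation-invariant} if every row of $A$ sums to zero. A \emph{copy} of $(A,\sigma)$ in $w$ is a vector $\mathbf x\in[N]^m$ such that $A\mathbf x=0$ and $w(x_l)=\sigma_l$ for all $l$. The entries of $\mathbf x$ need not be distinct. A word is \emph{$\cA$-free} if it has no copy of any constraint in the family $\cA$.

\begin{theorem}[Induced arithmetic removal]\label{thm:removal}
Let $\cA$ be a possibly infinite family of translation-invariant induced constraints, and let $\eps>0$. There are a finite subfamily $\cA_0\subseteq\cA$ and $\delta>0$ such that every word of length $N$ that is $\eps$-far from being $\cA$-free has at least $\delta N^{m-r}$ copies of some $(A,\sigma)\in\cA_0$, where $A$ is $r\times m$.
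\end{theorem}

\subsubsection{Limits of the removal lemma}

Two natural extensions of Theorem~\ref{thm:removal} are false.

\begin{theorem}\label{thm:false}
Theorem~\ref{thm:removal} fails for $\eps=1/5$ in each of the following settings:
\begin{enumerate}
\item[(i)] the constraints are not required to be translation-invariant;
\item[(ii)] $[N]$ is replaced by $\Z/N\Z$ with $N$ prime, and the equations are read modulo $N$.
\end{enumerate}
\end{theorem}

Both counterexamples use infinite families. We do not know whether either extension holds for finite families. Our proof of Theorem~\ref{thm:main} uses compactness and gives no explicit bounds.

\subsection{Overview of Proofs}

Over $\F_p^n$, the argument of \cite{BFHHL} partitions the domain by a high-rank collection of non-classical polynomials. Inside every atom it selects a subatom on which the function is very regular. It then recolors the atom, using only colors that are popular in that subatom. The key point is an equidistribution theorem: the values of the polynomials on a linear pattern satisfy no relations except those forced by their degrees and depths. So any pattern that survives the recoloring is consistent with the selected subatoms, and it occurs there many times.

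Over the integers, the map to atoms becomes an orbit $n\mapsto g(n)\Gamma$ on a nilmanifold $G/\Gamma$. The equidistribution theorem has a counterpart, the counting lemma of Green and Tao \cite{GT10a}. The selection of subatoms has no direct counterpart. If we cut the nilmanifold into small cells, then patterns near the boundaries of the cells may be consistent with no choice of representatives. These patterns are rare, but we are not allowed to leave even one.

We therefore select a representative for each \emph{position} of the word. Suppose that $w_1,w_2,\dots$ are counterexamples to Theorem~\ref{thm:main}, of lengths $N_j\to\infty$. Along a subsequence they are all described, up to a small error, by the same functions on the same nilmanifold. Only their orbits $g_j$ differ. Fix a large $i$, and let $j$ be much larger. The entire orbit $(g_i(n)\Gamma)_{n\le N_i}$ satisfies the relations forced on an $N_i$-term progression. By equidistribution, a positive proportion of the progressions $x+nz$ in $[N_j]$ follow this orbit closely.

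We recolor position $n$ of $w_i$ with a color that is popular at $x+nz$. The resulting word has positive density in $w_j$, so it belongs to $\cP$. It is close to $w_i$ provided that few of the points $x+nz$ lie in the error set of the decomposition.

This last condition needs care. The proportion of suitable progressions depends on $N_i$, and it can be far smaller than the density of the error set. We construct a distribution on them whose \emph{average one-point marginal} is at most $7$ times the uniform distribution, up to a negligible error. This is Theorem~\ref{thm:select}, which takes the place of subatom selection.

\subsection{Comparison with Previous Work}

Green \cite{Gre05} proved the arithmetic removal lemma for one equation. Kr\'al', Serra and Vena \cite{KSV12} and Shapira \cite{Sha10} proved it for systems. These results allow deletion, and so they apply to monotone properties.

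Induced removal over $\F_p^n$ was developed by Bhattacharyya, Grigorescu and Shapira \cite{BGS}, by Bhattacharyya, Fischer and Lovett \cite{BFL}, and in \cite{BFHHL}. Fox, Tidor and Zhao \cite{FTZ} treated patterns of complexity one without translation invariance, and Tidor and Zhao \cite{TZ22} treated all linear-invariant subspace-hereditary properties. These proofs use factors with finitely many atoms. To our knowledge, no general induced removal lemma was known in the integers, even for finite families of patterns of complexity one. For words, testability was known for properties closed under taking \emph{arbitrary} subsequences; see \cite{ABF,HKP}. That requirement is much stronger than ours.

We borrow several ideas besides those of \cite{BFHHL}. Repairing an object from the support of a limit is the method of Lov\'asz and Szegedy \cite{LS10} for graphs, and Szegedy \cite{Sze12} developed limits of functions on abelian groups. Candela and Sisask \cite{CS14} compared different scales through a common nilmanifold. Increasing the degree until the energy stabilizes is the way that \cite{TZ22} handles unbounded complexity. Finally, Green and Tao \cite{GT10a} used a weight concentrated near constant progressions to prove Szemer\'edi's theorem. Our weight is a relative of theirs, concentrated near the orbit of a whole word.

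\subsection{Organization}

Section~\ref{sec:prep} states the results that we quote. Section~\ref{sec:equid} proves the selection theorem. Section~\ref{sec:test} proves Theorem~\ref{thm:main} and its consequences, and Section~\ref{sec:false} proves Theorem~\ref{thm:false}.

\section{Preparation}\label{sec:prep}

\subsection{Notation}

We work with a sequence of lengths $N_j\to\infty$, and we pass to subsequences freely. The symbol $o(1)$ refers to $j\to\infty$ with all other parameters fixed. For real functions on $[N]$, put $\langle f,f'\rangle=\E_{n\in[N]}f(n)f'(n)$ and $\|f\|_2=\langle f,f\rangle^{1/2}$.

\subsection{Gowers Norms}

For $f:\Z/M\Z\to\R$, the Gowers norm is defined by
\[
\|f\|_{U^{s+1}}^{2^{s+1}}=\E_{x,h_1,\dots,h_{s+1}}\ \prod_{I\subseteq[s+1]}f\Big(x+\sum_{l\in I}h_l\Big).
\]
For $f:[N]\to\R$, extend $f$ by zero to $\Z/M\Z$ with $M\ge2^{s+1}N$, and divide its norm by that of $1_{[N]}$.

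A sequence of functions $u_j:[N_j]\to\R$ is \emph{$s$-uniform} if it is uniformly bounded and $\|u_j\|_{U^{s+1}}\to0$. If $s\le t$, then every $t$-uniform sequence is $s$-uniform. We use the generalized von Neumann theorem in the following form.

\begin{lemma}[{\cite[Section 4 and Proposition 7.1]{GT10b}}]\label{lem:gvn}
Let $k\ge2$, and let $f^1_j,\dots,f^k_j:[N_j]\to\R$ be uniformly bounded and extended by zero. If one of these $k$ sequences is $k$-uniform, then
\[
\sum_{x\in\Z,\ z\ge1}\ \prod_{n=1}^kf^n_j(x+nz)=o(N_j^2).
\]
\end{lemma}

\subsection{Nilmanifolds and Factors}

We follow the conventions of \cite{GT10a}. A \emph{filtered nilmanifold of degree at most $s$} is a quotient $X=G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice. It comes with a rational filtration
\[
G=G_{(0)}=G_{(1)}\supseteq G_{(2)}\supseteq\dots\supseteq G_{(s+1)}=\{1\},\qquad [G_{(a)},G_{(b)}]\subseteq G_{(a+b)},
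\]
and with a Mal'cev basis, which determines a metric $d_X$. Let $\mu$ be the $G$-invariant probability measure on $X$. The \emph{complexity} of $X$ bounds its dimension, its degree and the heights of its rational structure constants. Up to isomorphism, there are finitely many $X$ of bounded complexity.

A \emph{polynomial sequence} is a map $g:\Z\to G$ of the form
\[
g(n)=g_0\,g_1^{\binom n1}\cdots g_s^{\binom ns},\qquad g_l\in G_{(l)}.
\]
Polynomial sequences form a group under pointwise multiplication. This group is preserved by the substitutions $n\mapsto x+nz$. It contains $n\mapsto a^{P(n)}$ whenever $a\in G_{(l)}$ and $P$ is a real polynomial of degree at most $l$.

The analogue of high rank is \emph{$(A,N)$-irrationality}, defined in \cite[Appendix A]{GT10a}. It asks that $\|\xi(g_l)\|_{\R/\Z}\ge A/N^l$ for every $l\in[s]$ and every nontrivial $l$-horizontal character $\xi$ of complexity at most $A$. We need only the two theorems quoted below, and the fact that the condition becomes stronger as $A$ grows.

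\begin{definition}[Regular factors]
A \emph{regular factor of degree $s$} consists of a filtered nilmanifold $X$ of degree at most $s$, an integer $q\ge1$, and polynomial sequences $g_j$ that are $(A_j,N_j)$-irrational for some $A_j\to\infty$. We denote it by $\gamma$, where
\[
\gamma_j(n)=\big(g_j(n)\Gamma,\ n\bmod q,\ n/N_j\big)\in Y:=X\times\Z/q\Z\times[0,1]\qquad(n\in[N_j]).
\]
The metric $d_Y$ is the sum of $d_X$, the discrete metric and the usual distance on $[0,1]$.
\end{definition}

Note that $Y$ does not depend on $j$.

\begin{lemma}[{Converse to the inverse theorem, \cite[Appendix G]{GTZ11}}]\label{lem:conv}
Let $\gamma^1,\dots,\gamma^r$ be regular factors of degree $s$, and let $\Phi$ be a Lipschitz function on the product of their spaces. If $u_j$ is $s$-uniform, then $\langle u_j,\Phi(\gamma^1_j,\dots,\gamma^r_j)\rangle\to0$.
\end{lemma}

The cited result concerns polynomial nilsequences of bounded complexity. Our extra coordinates are covered by regarding $n/q$ and $n/(2N_j)$ as linear sequences in $\R/\Z$.

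\subsection{Regularity and Counting}

The first theorem rests on the inverse theorem of Green, Tao and Ziegler \cite{GTZ12}.

\begin{theorem}[{\cite[Theorem 1.2]{GT10a}}]\label{thm:reg}
Given $s\ge1$, $\eta>0$ and a growth function $\cF$, there is $M_0$ such that every $f:[N]\to[0,1]$ can be written, for some $M\le M_0$, as
\[
f(n)=F\big(g(n)\Gamma,\ n\bmod q,\ n/N\big)+e(n)+u(n).
\]
Here $G/\Gamma$ has degree at most $s$. Its complexity, the modulus $q$ and the Lipschitz norm of $F$ are at most $M$. The sequence $g$ is $(\cF(M),N)$-irrational, and the first term takes values in $[0,1]$. Finally, $|e|,|u|\le1$, $\|e\|_2\le\eta$ and $\|u\|_{U^{s+1}}\le1/\cF(M)$.
\end{theorem}

Let $\Psi=(\psi_1,\dots,\psi_m)$ be integer linear forms in $D$ variables, each with first coefficient $1$. Let $V_l\subseteq\R^m$ be the span of the vectors $(\psi_1(\mathbf n)^a,\dots,\psi_m(\mathbf n)^a)$ with $\mathbf n\in\Z^D$ and $1\le a\le l$. The \emph{Leibman group} $G^\Psi\le G^m$ is generated by the elements $(b^{v_1},\dots,b^{v_m})$ with $l\ge1$, $b\in G_{(l)}$ and $v\in V_l$. It contains the diagonal copy of $G$. The quotient $G^\Psi/(G^\Psi\cap\Gamma^m)$ is a closed subnilmanifold of $X^m$, and we write $\mu_\Psi$ for its invariant probability measure.

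\begin{theorem}[{\cite[Theorem 1.11]{GT10a}}]\label{thm:count}
Fix a regular factor and a system $\Psi$ as above. For a Lipschitz function $\Phi$ on $X^m$, a convex set $\Omega\subseteq[-N_j,N_j]^D$ and a coset $\Lambda$ of $q\Z^D$,
\[
\sum_{\mathbf n\in\Omega\cap\Lambda}\Phi\big(g_j(\psi_1(\mathbf n))\Gamma,\dots,g_j(\psi_m(\mathbf n))\Gamma\big)=\frac{\operatorname{vol}\Omega}{q^D}\int\Phi\,d\mu_\Psi+o(N_j^D).
\]
The error is uniform in $\Omega$, in $\Lambda$ and over $\Phi$ of bounded Lipschitz norm.
\end{theorem}

The corrected version of \cite{GT10a} assumes that $\Psi$ has the flag property; see \cite{Alt}. Translation-invariant systems such as ours have it. By uniform approximation, the formula also holds for each fixed continuous $\Phi$.

\section{Equidistribution of Regular Factors}\label{sec:equid}

Fix a regular factor $\gamma$. For an integer $N\ge2$, let $H\le G^N$ be the Leibman group of the forms $(x+nz)_{n\in[N]}$. Let $Z\subseteq X^N$ be its nilmanifold, with invariant measure $\mu_Z$. Put
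\[
\zeta_j(x,z)=\big(g_j(x+nz)\Gamma\big)_{n\in[N]},\qquad H_n=\{h\in H:h_n=1\}.
\]

\begin{lemma}[Consistency]\label{lem:cons}
The group $H$ consists of the tuples $(g(1),\dots,g(N))$ with $g$ a polynomial sequence. In particular, $\zeta_j(x,z)\in Z$ for all $j,x,z$. Moreover, $H_n$ acts transitively on every fiber of the projection $Z\to X$, $\zeta\mapsto\zeta_n$.
\end{lemma}

\begin{proof}
For this system, $V_l$ is the space of polynomials in $n$ of degree at most $l$, restricted to $[N]$. So every generator of $H$ comes from a polynomial sequence. Conversely, each factor $g_l^{\binom nl}$ of a polynomial sequence gives a generator.

Suppose that $a,b\in H$ and $b_n=a_n\lambda$ with $\lambda\in\Gamma$. Multiply $a$ on the right by $(\lambda,\dots,\lambda)\in H\cap\Gamma^N$, which does not change its image in $Z$. Then $a_n=b_n$, so $ba^{-1}\in H_n$.
\end{proof}

We next show that a weight defined on $Z$ sees a single term of the progression only through the factor.

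\begin{theorem}[Relative equidistribution]\label{thm:rel}
Let $n\in[N]$. Let $\omega$ be a continuous probability density on $Z$ whose $n$-th marginal has a continuous density $\kappa_n$ with respect to $\mu$. Let each of $U_j$ and $S_j$ be the intersection of a residue class modulo $q$ with $N_j$ times a fixed subinterval of $[0,1]$ of positive length. Then
\[
\E_{u\in U_j}\Big|\E_{z\in S_j}\omega\big(\zeta_j(u-nz,z)\big)-\kappa_n\big(g_j(u)\Gamma\big)\Big|^2=o(1).
\]
\end{theorem}

\begin{proof}
Put $\tilde\omega(\zeta)=\omega(\zeta)-\kappa_n(\zeta_n)$, and extend it continuously to $X^N$. By Lemma~\ref{lem:cons}, each fiber of $\zeta\mapsto\zeta_n$ is a homogeneous space of $H_n$, so it carries at most one $H_n$-invariant probability measure. The conditional measures of $\mu_Z$ on these fibers are $H_n$-invariant. Hence, for $\mu$-almost every $y$, the function $\tilde\omega$ has mean zero with respect to the invariant measure on the fiber over $y$.

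The quantity to be estimated equals
\[
\E_{u\in U_j}\ \E_{z,z'\in S_j}\tilde\omega\big(\zeta_j(u-nz,z)\big)\,\tilde\omega\big(\zeta_j(u-nz',z')\big).
\]
Let $\Psi'$ consist of the form $u$, together with $u+(m-n)z$ and $u+(m-n)z'$ for $m\in[N]\setminus\{n\}$. We regard $G^{\Psi'}$ as a group of pairs $(a,b)\in G^N\times G^N$ with $a_n=b_n$. Its generators lie in $H\times H$. By Theorem~\ref{thm:count}, the average above tends to
\begin{equation}\label{eq:double}
\int\tilde\omega(\zeta)\,\tilde\omega(\zeta')\,d\mu_{\Psi'}(\zeta,\zeta').
\end{equation}

We claim that $H_n\times\{1\}\subseteq G^{\Psi'}$. By Lemma~\ref{lem:cons}, an element of $H_n$ has the form
\[
\Big(\prod_{l=1}^s b_l^{\binom{m-n}{l}}\Big)_{m\in[N]},\qquad b_l\in G_{(l)}.
\]
Evaluate the $a$-th powers of the forms at $(u,z,z')=(0,1,0)$. This gives the vector that equals $(m-n)^a$ on the first half of the coordinates and $0$ on the second. For $l\ge1$, the polynomial $\binom{m-n}l$ is a linear combination of $(m-n)^a$ with $1\le a\le l$. So each factor above, paired with the identity, is a generator of $G^{\Psi'}$. This proves the claim.

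Now condition on $\zeta'$ in \eqref{eq:double}. The point $\zeta$ lies in the fiber over $\zeta'_n$, and by the claim its conditional law is $H_n$-invariant. The law of $\zeta'_n$ is $\mu$, since $G^{\Psi'}$ contains the diagonal. The conditional mean of $\tilde\omega(\zeta)$ is therefore almost surely zero, and \eqref{eq:double} vanishes.
\end{proof}

We can now find the orbit at one scale inside the orbits at much larger scales. The constant $C$ below may depend very badly on $i$. What matters is that the constant in (iii) does not depend on it.

\begin{theorem}[Progression Selection]\label{thm:select}
Let $\gamma$ be a regular factor and let $0<\theta\le1/6$. Let $i$ be sufficiently large, and put $N=N_i$. There are a constant $C$ and, for all large $j$, probability distributions $\lambda_j$ on the pairs $(x,z)$ with $z\ge1$ and $x+z,\dots,x+Nz\in[N_j]$, such that:
\begin{enumerate}
\item[(i)] every pair has probability at most $C/N_j^2$;
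\item[(ii)] every pair in the support satisfies $d_Y\big(\gamma_j(x+nz),\gamma_i(n)\big)\le3\theta$ for all $n\in[N]$;
\item[(iii)] uniformly over all sets $B\subseteq[N_j]$,
\[
\frac1N\sum_{n=1}^N\Pr_{(x,z)\sim\lambda_j}[x+nz\in B]\le\frac{7|B|}{N_j}+o(1).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Choosing $i$.} Let $a$ be a random element of $G$ with a smooth compactly supported density $\varphi$. Take the support so close to the identity that $d_X(ay,y)\le\theta/2$ for all $y\in X$. Normalize Haar measure so that $\Gamma$ has covolume $1$. For $y'=b'\Gamma$, the point $ay'$ has density
\[
K(y,y')=\sum_{\lambda\in\Gamma}\varphi(b\lambda b'^{-1})\qquad(y=b\Gamma)
\]
with respect to $\mu$. The kernel $K$ is smooth on $X\times X$. Since $\mu$ is invariant, $\int K(y,y')\,d\mu(y')=1$ for every $y$.

Apply Theorem~\ref{thm:count} to the single form $n$ and the functions $K(y,\cdot)+1$, which have integral $2$ and bounded Lipschitz norm. For all large $i$, with $N=N_i$, we obtain
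\begin{equation}\label{eq:window}
\sum_{n\in J,\ n\equiv r\ (\mathrm{mod}\ q)}\big(K(y,g_i(n)\Gamma)+1\big)\le\frac{7\theta N}{q}
\end{equation}
for every $y\in X$, every residue $r$ and every interval $J\subseteq[N]$ of length at most $3\theta N$. Fix such an $i$.

\medskip\noindent
\emph{The weight.} Let $h$ be a random element of $H$, independent of $a$, with a smooth density supported very close to the identity. Consider the random point
\[
\big(h_n\,a\,g_i(n)\Gamma\big)_{n\in[N]}.
\]
It lies in $Z$ by Lemma~\ref{lem:cons}. The formula for $K$, applied in the group $H$, shows that it has a continuous density $\omega$ with respect to $\mu_Z$. Its $n$-th marginal has the continuous density
\[
\kappa_n(y)=\E_hK(h_n^{-1}y,\,g_i(n)\Gamma).
\]
If the support of $h$ is small enough, then for all $n\in[N]$,
\begin{equation}\label{eq:weight}
\kappa_n(y)\le K(y,g_i(n)\Gamma)+1\ \text{ for all }y,\qquad d_X(\zeta_n,g_i(n)\Gamma)\le\theta\ \text{ whenever }\omega(\zeta)>0.
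\end{equation}

\medskip\noindent
\emph{The distribution.} Write $M=N_j$, and define sets of integers
\begin{align*}
T&=\{x\equiv0\ (\mathrm{mod}\ q):\ 0<x\le\theta M\},\\
S&=\{z\equiv1\ (\mathrm{mod}\ q):\ (1-2\theta)M/N\le z\le(1-\theta)M/N\},\\
U^n&=\{u\equiv n\ (\mathrm{mod}\ q):\ 0<u-(1-2\theta)nM/N\le2\theta M\}.
\end{align*}
If $(x,z)\in T\times S$ and $n\in[N]$, then $x+nz\in U^n\subseteq[M]$. Let $\lambda_j$ be the distribution on $T\times S$ proportional to $\omega(\zeta_j(x,z))$. By Theorem~\ref{thm:count}, this weight has mean $1+o(1)$ on $T\times S$.

Part (i) follows because $\omega$ is bounded and $|T||S|=(1+o(1))\theta^2M^2/(q^2N)$. Part (ii) follows from \eqref{eq:weight}, because every $u\in U^n$ satisfies $u\equiv n\pmod q$ and $|u/M-n/N|\le2\theta$.

For (iii), substitute $u=x+nz$ and drop the condition $u-nz\in T$, which is allowed as $\omega\ge0$. Theorem~\ref{thm:rel} and the Cauchy--Schwarz inequality give, uniformly in $B$,
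\begin{align*}
\Pr_{\lambda_j}[x+nz\in B]
&\le\frac{1+o(1)}{|T|}\sum_{u\in U^n\cap B}\ \E_{z\in S}\omega\big(\zeta_j(u-nz,z)\big)\\
&=\frac q{\theta M}\sum_{u\in U^n\cap B}\kappa_n\big(g_j(u)\Gamma\big)+o(1).
\end{align*}
The average of the last expression over $n\in[N]$ is
\[
\frac1M\sum_{u\in B}\ \frac q{\theta N}\sum_{n\,:\,u\in U^n}\kappa_n\big(g_j(u)\Gamma\big)+o(1).
\]
For fixed $u$, the integers $n$ in the inner sum lie in one residue class modulo $q$. They also lie in an interval of length at most $2\theta N/(1-2\theta)\le3\theta N$. By \eqref{eq:weight} and \eqref{eq:window}, the inner sum is at most $7\theta N/q$. This proves (iii).
\end{proof}

\section{Property Testing}\label{sec:test}

\subsection{Decomposition Theorems}

We first restate Theorem~\ref{thm:reg} so that a single nilmanifold serves all $j$.

\begin{lemma}\label{lem:one}
Let $f_j:[N_j]\to[0,1]$, and let $s\ge1$ and $\eta>0$. Along a subsequence,
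\[
f_j=F\circ\gamma_j+e_j+u_j,
\]
where $\gamma$ is a regular factor of degree $s$, the function $F:Y\to[0,1]$ is Lipschitz, $\|e_j\|_2\le\eta$, and $u_j$ is $s$-uniform.
\end{lemma}

\begin{proof}
Call $j$ \emph{$(M,A)$-good} if $f_j$ has a decomposition as in Theorem~\ref{thm:reg}, with complexity bound $M$, with $\|e\|_2\le\eta/2$, and with $A$ in place of $\cF(M)$. We claim that for some integer $M$ and every $A$, infinitely many $j$ are $(M,A)$-good.

If not, then for each integer $M$ there is $A(M)$ such that only finitely many $j$ are $(M,A(M))$-good. Apply Theorem~\ref{thm:reg} with a growth function satisfying $\cF(M)\ge A(\lceil M\rceil)$. It shows that every $j$ is $(M,A(M))$-good for some integer $M\le\lceil M_0\rceil$. This is a contradiction.

Choose a subsequence of $(M,A_j)$-good indices with $A_j\to\infty$. On a further subsequence, the nilmanifold and the modulus are constant. Truncate the Lipschitz functions to $[0,1]$. By the Arzel\`a--Ascoli theorem, we may assume that they converge uniformly to some $F$. Absorb the difference into $e_j$.
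\end{proof}

We need one factor for all the colors. Since a product of irrational sequences need not be irrational, we encode several functions as one.

\begin{lemma}\label{lem:many}
Lemma~\ref{lem:one} holds simultaneously for $R$ sequences $f_{1,j},\dots,f_{R,j}$, with a common regular factor $\gamma$ and Lipschitz functions $F_1,\dots,F_R$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:one} to each sequence in turn, with error $\eta/4$. Let $a_j:[N_j]\to[0,1]^R$ be the vector of the $R$ structured parts. Pass to a subsequence along which the distribution of $a_j$ converges weakly to a measure $\nu$.

There are Lipschitz maps $\Enc:[0,1]^R\to[0,1]$ and $\Dec:[0,1]\to[0,1]^R$ with
\[
\int|\Dec(\Enc(a))-a|^2\,d\nu(a)<(\eta/4)^2.
\]
To construct them, take a fine grid whose hyperplanes are $\nu$-null, and shrink its cells slightly. Let $\Enc$ take distinct constant values on the shrunken cells, and let $\Dec$ send each of these values to a point of its cell. Then extend both maps. Let $L\ge1$ be a Lipschitz constant for $\Dec$.

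Apply Lemma~\ref{lem:one} to $b_j=\Enc\circ a_j$ with error $\eta/(4L)$, and write $b_j=\Phi\circ\gamma_j+e_j+u_j$. Lemma~\ref{lem:conv} gives $\langle b_j-\Phi\circ\gamma_j,u_j\rangle=o(1)$. Hence
\[
\|b_j-\Phi\circ\gamma_j\|_2^2=\langle b_j-\Phi\circ\gamma_j,e_j\rangle+o(1),
\]
and so $\|b_j-\Phi\circ\gamma_j\|_2\le\eta/(4L)+o(1)$.

Let $F_c$ be the $c$-th coordinate of $\Dec\circ\Phi$. Then $F_c\circ\gamma_j$ is within $\eta/2+o(1)$ of the $c$-th coordinate of $a_j$ in $L^2$. Absorb this difference into the $L^2$ error of $f_{c,j}$.
\end{proof}

The degree that we need will depend on the length of a word chosen later. The next theorem shows that, from some point on, raising the degree changes the structured parts very little.

\begin{theorem}[Decomposition in all degrees]\label{thm:decomp}
Let $w_j$ be words of lengths $N_j\to\infty$. Along a subsequence, for every $s\ge1$ there are a regular factor $\gamma^s$ of degree $s$ and decompositions
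\[
1_{[w_j=c]}=p^s_{c,j}+e^s_{c,j}+u^s_{c,j}\qquad(c\in[R]),
\]
defined for all large $j$, such that:
\begin{enumerate}
\item[(i)] $p^s_{c,j}=F^s_c\circ\gamma^s_j$ for a Lipschitz function $F^s_c$ with values in $[0,1]$;
\item[(ii)] $\|e^s_{c,j}\|_2\le2^{-s}$, and $u^s_{c,j}$ is $s$-uniform;
\item[(iii)] $\|\sum_cp^s_{c,j}-1\|_2\le R2^{-s}+o(1)$;
\item[(iv)] $\displaystyle\lim_{s\to\infty}\ \sup_{t\ge s}\ \limsup_{j\to\infty}\ \sum_c\|p^t_{c,j}-p^s_{c,j}\|_2^2=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (i) and (ii) follow from Lemma~\ref{lem:many} and a diagonal argument. We may also assume that $E_s=\lim_j\sum_c\|p^s_{c,j}\|_2^2\in[0,R]$ exists for every $s$. We omit the index $j$ from the notation.

The function $b=\sum_cp^s_c-1$ is a Lipschitz function of $\gamma^s$, and it equals $-\sum_c(e^s_c+u^s_c)$. By Lemma~\ref{lem:conv}, $\|b\|_2^2\le R2^{-s}\|b\|_2+o(1)$. This gives (iii).

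For $t\ge s$ we have $p^t_c-p^s_c=(e^s_c-e^t_c)+(u^s_c-u^t_c)$, and the last term is $s$-uniform. So Lemma~\ref{lem:conv} gives $|\langle p^t_c-p^s_c,p^s_c\rangle|\le2^{1-s}+o(1)$. Expanding the square,
\[
0\le\limsup_j\sum_c\|p^t_c-p^s_c\|_2^2\le E_t-E_s+4R2^{-s}.
\]
It follows that $\liminf_tE_t\ge\limsup_sE_s$, so the sequence $E_s$ converges. The same inequality now gives (iv).
\end{proof}

\subsection{Proof of Testability}

We prove the following statement, in which no property appears.

\begin{theorem}\label{thm:embed}
Let $w_j$ be words of lengths $N_j\to\infty$, and let $0<\eps<1$. There are an index $i$ and a word $v$ of length $N_i$ such that
\[
\dist(v,w_i)\le\eps\qquad\text{and}\qquad\limsup_{j\to\infty}\rho(v,w_j)>0.
\]
\end{theorem}

\begin{proof}
We choose the parameters in the order $\tau,s,\theta,i,t$, and then let $j\to\infty$.

\paragraph{Decomposing by regular factors.}
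Put $\tau=\eps/(16R)$, and pass to the subsequence given by Theorem~\ref{thm:decomp}. Fix $s$ such that $2^{-s}\le\tau$ and
\begin{equation}\label{eq:cauchy}
\limsup_j\sum_c\|p^t_{c,j}-p^s_{c,j}\|_2^2\le\tau^4\qquad\text{for all }t\ge s.
\end{equation}
Fix $0<\theta\le1/6$ so small that each $F^s_c$ changes by at most $\tau$ between points at distance at most $3\theta$.

\paragraph{Unpopular positions.}
Call a position $n\in[N_i]$ \emph{unpopular} if $p^s_{c,i}(n)<3\tau$ for its own color $c=w_i(n)$. Let $\chi:[0,1]\to[0,1]$ be a Lipschitz function that equals $1$ on $[0,3\tau]$ and $0$ on $[4\tau,1]$. By Lemma~\ref{lem:conv}, the fraction of unpopular positions is at most
\[
\sum_c\big\langle p^s_{c,i}+e^s_{c,i}+u^s_{c,i},\ \chi\circ p^s_{c,i}\big\rangle\le R(4\tau+2^{-s})+o_{i\to\infty}(1).
\]
Fix $i$ so large that this fraction is at most $6R\tau$, that $N:=N_i\ge2$, and that Theorem~\ref{thm:select} applies to $\gamma^s$, $\theta$ and $i$. Let $C$ and $\lambda_j$ be given by that theorem. Put
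\[
\beta=\frac{(\tau/R)^N}{4C},
\]
and fix $t\ge\max(s,N)$ so large that
\begin{equation}\label{eq:t}
N2^{-t}\le\beta/2\qquad\text{and}\qquad28NR^24^{-t}\le1/8.
\end{equation}

\paragraph{Selecting progressions.}
Let $j$ be large, and define
\begin{align*}
B_j&=\{u\in[N_j]:\ |p^t_{c,j}(u)-p^s_{c,j}(u)|>\tau\text{ for some }c\},\\
B'_j&=\{u\in[N_j]:\ \textstyle\sum_cp^t_{c,j}(u)<1/2\}.
\end{align*}
By \eqref{eq:cauchy}, the density of $B_j$ is at most $\tau^2+o(1)$. By Theorem~\ref{thm:decomp}(iii), the density of $B'_j$ is at most $4R^24^{-t}+o(1)$.

Call a pair $(x,z)$ in the support of $\lambda_j$ \emph{good} if at most $\tau N$ of the points $x+z,\dots,x+Nz$ lie in $B_j$ and none lies in $B'_j$. We apply Theorem~\ref{thm:select}(iii) to both sets. The expected fraction of the points that lie in $B_j$ is at most $8\tau^2\le\tau/2$. So the first condition fails with probability at most $1/2$. By \eqref{eq:t}, the second fails with probability at most $1/4$. Thus the good pairs have $\lambda_j$-measure at least $1/4$. By Theorem~\ref{thm:select}(i), there are at least $N_j^2/(4C)$ of them.

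\paragraph{Cleanup.}
For each good pair we define a word $v$ of length $N$. If $n$ is not unpopular and $x+nz\notin B_j$, put $v(n)=w_i(n)$. Otherwise let $v(n)$ be a color $c$ that maximizes $p^t_{c,j}(x+nz)$. Then
\[
\dist(v,w_i)\le6R\tau+\tau\le\eps.
\]
We claim that
\begin{equation}\label{eq:popular}
p^t_{v(n),j}(x+nz)\ge\tau\qquad\text{for every }n\in[N].
\end{equation}
In the first case, put $c=w_i(n)$. The definition of $B_j$, Theorem~\ref{thm:select}(ii) and the choice of $\theta$ give
\[
p^t_{c,j}(x+nz)\ge p^s_{c,j}(x+nz)-\tau\ge p^s_{c,i}(n)-2\tau\ge\tau.
\]
In the second case, $x+nz\notin B'_j$, so the maximum is at least $1/(2R)\ge\tau$.

\paragraph{Counting the cleaned word.}
There are $R^N$ words of length $N$. So some word $v=v_j$ arises from at least $R^{-N}N_j^2/(4C)$ good pairs. All the functions $p^t_{c,j}$ are nonnegative, and \eqref{eq:popular} gives
\[
\sum_{x\in\Z,\ z\ge1}\ \prod_{n=1}^Np^t_{v(n),j}(x+nz)\ge\beta N_j^2.
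\]
Replace the factors by the indicators $1_{[w_j=v(n)]}$, one at a time. At each step the other factors lie in $[0,1]$. The term $e^t_{v(n),j}$ changes the sum by at most $2^{-t}N_j^2$. Since $t\ge N$, Lemma~\ref{lem:gvn} shows that the term $u^t_{v(n),j}$ changes it by $o(N_j^2)$. Therefore, by \eqref{eq:t},
\[
\rho(v_j,w_j)\ge\beta-N2^{-t}-o(1)\ge\beta/2-o(1).
\]
One word $v$ equals $v_j$ for infinitely many $j$, and it has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps<1$. Suppose that the theorem fails. Then for each $j$ there is a word $w_j$, $\eps$-far from $\cP$, such that $\rho(v,w_j)<1/j$ for every $v\notin\cP$ of length at most $j$.

Let $N_j$ be the length of $w_j$. Since $w_j\notin\cP$ and $\rho(w_j,w_j)\ge N_j^{-2}$, we have $N_j\ge\sqrt j$. Let $i$ and $v$ be given by Theorem~\ref{thm:embed}. As $w_i$ is $\eps$-far from $\cP$, we have $v\notin\cP$. But then $\rho(v,w_j)<1/j$ for all $j\ge N_i$, a contradiction.
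\end{proof}

\subsection{Testers and the Removal Lemma}

The \emph{$k$-term test} chooses $a,z\in[N]$ uniformly at random. It reads $w$ at those of the positions $a,a+z,\dots,a+(k-1)z$ that lie in $[N]$. It rejects if some nonempty initial segment of the word it has read is not in $\cP$. If $\cP$ is hereditary, the test never rejects a member of $\cP$. For every $v\notin\cP$ of length at most $k$, it rejects with probability at least $\rho(v,w)$.

\begin{proof}[Proof of Theorems~\ref{thm:her} and~\ref{thm:local}]
Theorem~\ref{thm:her} follows by taking $k$ from Theorem~\ref{thm:main}.

Now let $\cP$ be $k$-locally characterized, and let $w$ be $\eps$-far from $\cP$. Theorem~\ref{thm:main} gives $v\notin\cP$ with $\rho(v,w)\ge\delta$. Some progression $v'$ of $v$, of length at most $k$, is not in $\cP$. Let it be given by $n\mapsto x'+nz'$, where we take $z'=1$ if $v'$ has length $1$. The map $(x,z)\mapsto(x+x'z,\,z'z)$ is injective, and it sends occurrences of $v$ in $w$ to occurrences of $v'$. So $\rho(v',w)\ge\delta$, and the $k$-term test rejects with probability at least $\delta$.
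\end{proof}

To pass from progressions to general systems, we use the removal lemma of \cite{KSV12,Sha10}. It states that for all $r\le m$ and $\eps'>0$ there is $\delta'>0$ with the following property. Let $A$ be an $r\times m$ matrix over a finite field $\F$, and let $X_1,\dots,X_m\subseteq\F$. If $A\mathbf x=0$ has at most $\delta'|\F|^{m-r}$ solutions in $X_1\times\dots\times X_m$, then all of them can be destroyed by deleting at most $\eps'|\F|$ elements from each $X_l$.

\begin{proof}[Proof of Theorem~\ref{thm:removal}]
Apply Theorem~\ref{thm:main} to the property of being $\cA$-free, and obtain $k$ and $\delta_0$. For each word $v$ of length at most $k$ that is not $\cA$-free, choose a constraint in $\cA$ that has a copy in $v$. These constraints form the finite family $\cA_0$.

Let $w$ be $\eps$-far from being $\cA$-free, and take such a word $v$ with $\rho(v,w)\ge\delta_0$. Let $(n_1,\dots,n_m)$ be a copy in $v$ of the chosen constraint $(A,\sigma)$. By translation invariance, $(x+n_1z,\dots,x+n_mz)$ is a copy in $w$ for at least $\delta_0N^2$ pairs $(x,z)$ with $z\in[N]$. For each $l$, a given position equals $x+n_lz$ for at most $N$ of these pairs.

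Let $L$ be the largest sum of the absolute values in a row of $A$, and choose a prime $P$ with $LN<P\le2LN$. A vector in $[N]^m$ solves $A\mathbf x=0$ modulo $P$ exactly when it does so over $\Z$. Put $X_l=w^{-1}(\sigma_l)\subseteq\F_P$ and $\eps'=\delta_0/(4Lm)$. Deleting $\eps'P$ elements from each $X_l$ affects at most $\delta_0N^2/2$ of our pairs, so it cannot destroy all the solutions. Hence $w$ has more than $\delta'P^{m-r}\ge\delta'N^{m-r}$ copies of $(A,\sigma)$. Let $\delta$ be the least value of $\delta'$ over $\cA_0$.
\end{proof}

\section{Counterexamples}\label{sec:false}

In each part of Theorem~\ref{thm:false} we construct a family $\cA$ and a sequence of colorings. The colorings are $1/5$-far from being $\cA$-free, but each fixed constraint in $\cA$ eventually has no copy in them.

\begin{proof}[Proof of Theorem~\ref{thm:false}(i)]
We use Besicovitch's construction of sets of multiples. By a theorem of Erd\H os \cite{Erd35}, the density of the integers with a divisor in $(T,2T]$ tends to $0$ as $T\to\infty$. We can therefore choose integers $T_1<T_2<\cdots$, growing rapidly, so that for every $J$ at most a quarter of the integers in $[2T_J]$ have a divisor in $\bigcup_{j<J}(T_j,2T_j]$.

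Use the colors $0$ and $1$. For each integer $a\in\bigcup_j(T_j,2T_j]$, forbid the solutions of $x_2=ax_1$ in which $x_2$ has color $0$. This gives two constraints for each $a$, one for each color of $x_1$.

Let $w_J$ be the word of length $2T_J$ that has color $1$ exactly at the integers with a divisor in $\bigcup_{j<J}(T_j,2T_j]$. It has no copy of a constraint coming from $j<J$. An $\cA$-free word of the same length has color $1$ on all of $(T_J,2T_J]$. Its distance from $w_J$ is therefore at least $1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:false}(ii)]
Choose primes $\ell_1,\ell_2,\dots$ with $\ell_J>10P_J$, where $P_J=\prod_{j<J}\ell_j$. Use the colors $0$, $1$ and $*$. For each $\ell=\ell_j$, forbid the arithmetic progressions of length $\ell^2$ whose color sequence has period $\ell$ and contains both $0$ and $1$. These are translation-invariant constraints, with equations $x_n-2x_{n+1}+x_{n+2}=0$.

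Fix $J$, and put $N=\ell_J$ and $P=P_J$. Give a real number $y$ the color $*$ if $\ell_j$ divides $\lfloor y\rfloor$ for some $j<J$. Otherwise give it the color $0$ if its fractional part satisfies $\{y\}<1/2$, and the color $1$ if not. This coloring has period $P$. Give $n\in\Z/N\Z$ the color of $Pn/N$, and call the result $f_J$.

At least half of the unit intervals modulo $P$ avoid the color $*$. So each of the colors $0$ and $1$ occurs in $f_J$ at least $\frac P2\big(\frac N{2P}-1\big)>N/5$ times. Any coloring of $\Z/N\Z$ that uses both $0$ and $1$ violates a constraint with $\ell=N$, along a progression with difference $1$. Hence $f_J$ is $1/5$-far from being $\cA$-free.

It remains to show that $f_J$ has no copy of a constraint with $\ell=\ell_j$ and $j<J$. Such a copy gives real numbers $y_n=y_0+n\alpha$, for $n\in[\ell^2]$, whose colors have period $\ell$ and include $0$ and $1$. Choose $a\in[\ell]$ such that $y_a$ has color $0$. Then the numbers $y_{a+m\ell}$ with $0\le m<\ell$ all have color $0$, so their fractional parts lie in $[0,1/2)$.

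Put $\xi=\{y_{a+\ell}\}-\{y_a\}$, and write $\ell\alpha=r+\xi$ with $r\in\Z$. Each difference $\{y_{a+(m+1)\ell}\}-\{y_{a+m\ell}\}$ with $0\le m<\ell-1$ lies in $(-1/2,1/2)$ and is congruent to $\xi$ modulo $1$. It therefore equals $\xi$, and so
\[
\lfloor y_{a+m\ell}\rfloor=\lfloor y_a\rfloor+mr\qquad(0\le m<\ell).
\]
None of these $\ell$ integers is divisible by $\ell$. Since $\ell$ is prime, it follows that $\ell\mid r$, and thus $\alpha\equiv\xi/\ell\pmod 1$.

For $a\le n\le a+\ell$, the fractional part $\{y_n\}$ now lies between $\{y_a\}$ and $\{y_{a+\ell}\}$, so it is less than $1/2$. The color $1$ is thus missing from a full period, which is a contradiction.
\end{proof}

\end{document}
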